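# The spherical honeycomb inequality and the least-perimeter partitions of the sphere into five and six equal areas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that L. Fejes Tóth's lower bound for the length of a partition of the sphere into $n$ convex regions of equal area holds for every $n\ge3$, with no assumption of convexity or connectedness. In particular, the cubical partition is the unique least-perimeter partition into six equal areas. We also prove that the unique minimizer for five equal areas is a triangular prism with Reuleaux triangles as bases.

## 1. Introduction

A *partition into $n$ equal areas* is a decomposition of the unit sphere $S^2$ into sets $R_1,\dots,R_n$ of finite perimeter, each of area $A=4\pi/n$. These *regions* need not be connected. The *length* of the partition is $L=\frac12\sum_i\operatorname{Per}(R_i)$. Uniqueness is always meant up to isometries, relabeling and null sets.

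### Previous results

The partition of least length was known for the following values of $n\ge2$:

- $n=2$: two hemispheres (Bernstein [2]);
- $n=3$: three lunes (Masters [11]);
- $n=4$: the tetrahedral partition (Engelstein [5]);
- $n=12$: the dodecahedral partition (Hales [9], using interval arithmetic).

Lawlor [10] extended the case $n=4$ to arbitrary areas. The multi-bubble theorems of Milman and Neeman [13] and the recent preprint of Wang [18] concern at most $d+2$ regions in $S^d$, so on $S^2$ they do not go beyond four regions.

The optimality of the cube for $n=6$ is stated as a conjecture in [5]; see also the concluding remarks of [9]. The cases $n=5$ and $n=6$ have been studied numerically [3, 4]. For general $n$, the isoperimetric inequality gives $L\ge2\pi\sqrt{n-1}$ [5, Cor. 3.2], and the minimum is asymptotic to $12^{1/4}\sqrt{4\pi n}$ [12]. Fejes Tóth [7] proved inequality (1) below under the assumption that all regions are convex.

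### New results

**Theorem A.** *For every $n\ge3$, every partition of $S^2$ into $n$ equal areas satisfies*
$$
L\ \ge\ \Lambda_n:=6(n-2)\arccos\left(\frac2{\sqrt3}\cos\frac{\pi n}{6(n-2)}\right).\tag{1}
$$
*Equality holds exactly for three equal lunes and for the regular tetrahedral, cubical and dodecahedral partitions.*

Theorem A is new for every $n\notin\{3,4,12\}$, and it contains the theorems for those three values as special cases. It is asymptotically sharp, since $\Lambda_n\sim12^{1/4}\sqrt{4\pi n}$. For $n=6$ it gives the following.

**Corollary B.** *The cubical partition, of length $12\arccos\frac13$, is the unique least-perimeter partition of $S^2$ into six equal areas.*

For $n=5$ the minimizer has curved edges and non-congruent regions. Let $T\subset S^2$ be a set of area $4\pi/5$ whose stereographic image from the south pole is a Reuleaux triangle centered at the origin. Let $T'$ be its mirror image in the equator. Join each vertex of $T$ to its mirror image by a meridian arc. We call the result the *Reuleaux prism*. Its length is about $13.43$.

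**Theorem C.** *The Reuleaux prism is the unique least-perimeter partition of $S^2$ into five equal areas.*

Thus the problem is now solved for all $n\le6$. The proofs need no computer; the decimals that appear are values of elementary functions at explicit points.

### Method

As in Hales's work [8, 9], we sum an inequality over faces and use Euler's formula. The new ingredient is an *effective length* of an oriented edge, defined through the Hopf fibration. The inequality for a face becomes the triangle inequality in $S^3$. The remaining work is a single inequality for one edge traversed in both directions.

Lifting spherical curves to obtain isoperimetric inequalities has precedents in [6, 19]. Our effective length is, up to a constant, a travel time in Zermelo's navigation problem [1]. For Theorem C we also use the idea, taken from [5], of combining area bounds for large components with Gauss–Bonnet estimates on pressures.

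## 2. Structure of minimizers

We use two known results.

**Isoperimetric inequality** [2]. A subset of $S^2$ of area $x$ has perimeter at least $B(x)=\sqrt{x(4\pi-x)}$. The function $B$ is concave.

**Existence and regularity** (Morgan [14]; see also [17] and [5, Thms. 2.1, 2.2]). A minimizer exists. The boundary of any minimizer is a finite network of circular arcs, meeting in threes at $120^\circ$. Each arc separates two different regions. There are *pressures* $p_1,\dots,p_n$ such that an edge with $R_i$ on its left and $R_j$ on its right has geodesic curvature $\kappa=p_i-p_j$.

A *face* is a component of the complement of the network. It inherits the pressure of its region. If a face $F$ is a disc with $m(F)$ sides, Gauss–Bonnet gives
$$
\int_{\partial F}\kappa=\frac\pi3\,\bigl(6-m(F)\bigr)-|F|.\tag{2}
$$

The next lemma collects standard ideas; compare [15, 13] for (a) and [17] for (b). Give $\mathbb R^{3,1}$ the form $\langle(v,\kappa),(v',\kappa')\rangle=v\cdot v'-\kappa\kappa'$.

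**Lemma 1.** *Consider a minimizer with $n\ge3$.*

*(a) One can assign a vector $w_F\in\mathbb R^{3,1}$ to each face so that the following holds, where $f_F(x)=\langle w_F,(x,1)\rangle$. If an edge separates $F$ from $F'$, then $w_F-w_{F'}$ is a unit spacelike vector with last coordinate $p_F-p_{F'}$. The edge lies on the circle $\{f_F=f_{F'}\}$, and along the edge $F$ is on the side $\{f_F>f_{F'}\}$.*

*(b) The network is connected, every face is a disc bounded by a simple closed curve, and two faces share at most one edge. Hence the dual graph is a simple triangulation of the sphere. If $n\ge4$, every face has at least three sides.*

*Proof.* (a) Let $x$ run along the edge at unit speed. Let $\nu$ be the unit normal pointing into $F$, and let $\kappa=p_F-p_{F'}$. Then $\nu'=-\kappa x'$, so $v=\nu+\kappa x$ is constant. It satisfies $v\cdot x=\kappa$ and $|v|^2-\kappa^2=1$.

Around a vertex, the three cyclically oriented normals sum to zero, and so do the three curvatures. Hence the three vectors $(v,\kappa)$ sum to zero. Since $S^2$ is simply connected, these vectors are the differences $w_F-w_{F'}$ of a function on the faces.

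(b) Suppose the network can be deformed continuously, keeping its edges circular and preserving areas and length, until a first moment when two distinct points of it collide. The limiting partition is again a minimizer. No two of its edges overlap along an arc, since it would then be shorter. So every edge of positive length still separates two different regions, and at least four arcs issue from the collision point. This contradicts regularity. Hence no such deformation exists.

If the network were disconnected, some face would have disconnected complement. We could rotate one component of that complement, with its contents, until it touched another. So the network is connected. It has vertices because $n\ge3$. The three faces at each vertex are distinct, so there are no loops and every face is a disc with simple boundary.

Suppose $F$ and $F'$ share two edges. By (a), both lie on one circle $S$, with $F$ on the same side. There is a simple closed curve through $F$ and $F'$ that crosses just these two edges. It splits the rest of the network into two parts, and each part contains one endpoint of each of the two edges.

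Rotate one part about the axis of $S$. One of the two edges lengthens and the other shortens by the same amount. The areas of $F$ and $F'$ are unchanged by (2), and every other face is fixed or moves rigidly. A collision occurs at the latest when the shrinking edge disappears. This is impossible, so two faces share at most one edge.

Finally, a simple triangulation of the sphere with at least four vertices has minimum degree at least three. ∎

## 3. Effective length

Fix $n\ge3$ and put
$$
c=1-\frac2n,\qquad q=\sqrt{1-c^2}=\frac{2\sqrt{n-1}}n,\qquad
\psi_*=\frac{\pi}{6c},\qquad \ell_*=2\arccos\frac{\cos\psi_*}{\cos(\pi/6)} .
$$
Then $A=2\pi(1-c)$, $\psi_*\le\pi/2$, and $\Lambda_n=(3n-6)\ell_*$.

### 3.1 Definition and the face inequality

Let $S^3\subset\mathbb C^2$ be the unit sphere. Write $(P,P')$ for the Hermitian product, linear in $P$. The distance on $S^3$ is given by $\cos d(P,P')=\operatorname{Re}(P,P')$. We use these standard facts about the Hopf map $S^3\to S^2$, whose fibers are the circles $\{e^{it}P\}$.

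- The images of $P$ and $P'$ are at distance $2\arccos|(P,P')|$.
- A piecewise smooth curve in $S^2$ has a *horizontal* lift $P(u)$, meaning that $(\dot P,P)=0$. The lift is unique up to a constant unit scalar and has half the length of the curve. Great circles lift to great circles.
- For the appropriate choice of orientation, the lift of the positively oriented boundary of a disc of area $X$ that starts at $P$ ends at $e^{iX/2}P$ (see [16]).

Let $\gamma$ be an oriented curve in $S^2$ whose horizontal lift runs from $P_0$ to $P_1$. The map $x\mapsto d(P_0,e^{icx}P_1)$ of $[0,\pi]$ into itself is $c$-Lipschitz, and $c<1$. So it has a unique fixed point $\psi(\gamma)$, which depends continuously on $P_0,P_1$ and does not depend on the choice of lift. We define the *effective length* $E(\gamma)$ by
$$
\psi(\gamma)=d\bigl(P_0,e^{ic\psi(\gamma)}P_1\bigr),\qquad E(\gamma)=2q\,\psi(\gamma).
$$

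**Lemma 2 (face inequality).** *Suppose the positively oriented boundary of a disc of area $X\le A$ consists of consecutive arcs $\gamma_1,\dots,\gamma_m$. Then*
$$\sum_jE(\gamma_j)\ge\sqrt{n-1}\;X .$$

*Proof.* Lift the boundary so that $\gamma_j$ lifts to an arc from $P_{j-1}$ to $P_j$. Then $P_m=e^{iX/2}P_0$. Put $\Psi_j=\psi(\gamma_1)+\dots+\psi(\gamma_j)$, with $\Psi_0=0$, and $\Psi=\Psi_m$.

The points $e^{ic\Psi_{j-1}}P_{j-1}$ and $e^{ic\Psi_j}P_j$ are at distance $\psi(\gamma_j)$. By the triangle inequality,
$$
\Psi\ge d\bigl(P_0,e^{i(c\Psi+X/2)}P_0\bigr).
$$
If $\Psi\le\pi$, then $c\Psi+X/2\le c\pi+A/2=\pi$, so the right side equals $c\Psi+X/2$. This gives $\Psi\ge\pi X/A$. The same bound is trivial if $\Psi>\pi$. Finally, $2q\pi/A=\sqrt{n-1}$. ∎

### 3.2 An auxiliary function

Write $\operatorname{sinc}y=(\sin y)/y$. For $0<x<\pi/(1+c)$ define $\rho(x)$ and $G(x)$ by
$$
e^{2\rho(x)}=\frac{\operatorname{sinc}((1-c)x)}{\operatorname{sinc}((1+c)x)},\qquad G(x)=\frac{\cos cx}{\cosh\rho(x)} .
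$$
Set
$$
\alpha=G(\psi_*),\qquad \beta=2q\psi_*-\alpha\ell_* .
$$

**Lemma 3.** *The function $G$ is positive and strictly decreasing. Moreover $1/\sqrt2<\alpha<1$ and*
$$
(2\alpha-1)\sqrt{2n-1}>\sqrt{n-1}.\tag{3}
$$

*Proof.* The function $g(y)=y\cot y$ decreases on $(0,\pi)$, so
$$2x\rho'(x)=g((1-c)x)-g((1+c)x)>0.$$
Also $\rho(0^+)=0$ and $0<cx<\pi/2$. Hence $0<G<1$ and $G$ is strictly decreasing.

Since $c\psi_*=\pi/6$, we have
$$
\alpha=\frac{\sqrt{3\lambda}}{1+\lambda},\qquad\text{where}\quad\lambda=\frac{\operatorname{sinc}(\psi_*-\pi/6)}{\operatorname{sinc}(\psi_*+\pi/6)}>1 .
$$
As $n$ increases, $\psi_*$ decreases. Since $\log\operatorname{sinc}$ is concave on $(0,\pi)$, $\lambda$ then decreases, and so $\alpha$ increases. The first three values are:

| $n$ | $\lambda$ | $\alpha$ | $(2\alpha-1)^2$ |
|---|---|---|---|
| 3 | $2$ | $\sqrt6/3$ | $0.4006\ldots>2/5$ |
| 4 | $3/2$ | $3\sqrt2/5$ | $0.485\ldots>3/7$ |
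| 5 | $8\sin10^\circ$ | $0.85445\ldots$ | $0.502\ldots>1/2$ |

Inequality (3) says that $(2\alpha-1)^2>(n-1)/(2n-1)$. The right side is $2/5$ for $n=3$, is $3/7$ for $n=4$, and is always less than $1/2$. ∎

### 3.3 The edge inequality

**Lemma 4 (edge inequality).** *We have $\beta>0$. Let $\gamma$ be a simple circular arc of length $\ell$ with distinct endpoints, and let $\bar\gamma$ be its reverse. Then*
$$
E(\gamma)\le\ell,\tag{4}
$$
$$
E(\gamma)+E(\bar\gamma)\le2(\alpha\ell+\beta).\tag{5}
$$
*Equality in (5) implies that $\gamma$ is a geodesic arc of length $\ell_*$.*

*Proof.* Parametrize a horizontal lift by arclength as $P(u)$, for $0\le u\le h=\ell/2$. Put
$$
\zeta(u)=(P(u),P(0)),\qquad z=\sqrt{1-|\zeta|^2}.
$$
For $u>0$ we have $z>0$, because $\gamma$ does not return to its starting point. The vectors $P(u),\dot P(u)$ form a unitary basis of $\mathbb C^2$, so $|\dot\zeta|=z$. Write $\dot\zeta=-z\omega$ with $|\omega|=1$.

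Let $\psi_+(u)$ and $\psi_-(u)$ be the values of $\psi$ on the corresponding initial piece of $\gamma$ and on its reverse. They are continuous and vanish at $u=0$. By definition,
$$
\cos\psi_\pm=\operatorname{Re}\zeta_\pm,\qquad\text{where}\quad \zeta_+=e^{ic\psi_+}\zeta,\quad \zeta_-=e^{ic\psi_-}\bar\zeta .\tag{6}
$$
In Steps 1–3 we take $u>0$, so that $0<\psi_\pm<\pi$.

*Step 1: the derivatives of $\psi_\pm$.* Since $|\zeta_\pm|^2=1-z^2$, we have $\sin^2\psi_\pm-(\operatorname{Im}\zeta_\pm)^2=z^2$. So there are real numbers $\theta_\pm$ with
$$
\sin\psi_\pm=z\cosh\theta_\pm,\qquad \operatorname{Im}\zeta_\pm=z\sinh\theta_\pm .\tag{7}
$$
Write $c=\tanh\theta_0$, so that $q=1/\cosh\theta_0$. Then
$$\sin\psi_\pm-c\operatorname{Im}\zeta_\pm=zq\cosh(\theta_\pm-\theta_0)>0.$$
By the implicit function theorem $\psi_\pm$ are smooth, and differentiating (6) gives
$$
q\dot\psi_\pm=\frac{\operatorname{Re}\bigl(e^{\pm ic\psi_\pm}\omega\bigr)}{\cosh(\theta_\pm-\theta_0)} .\tag{8}
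$$
In particular $q\dot\psi_+\le1$, which proves (4).

*Step 2: an identity for the means.* Put
$$
\phi=\frac{\psi_++\psi_-}2,\qquad t=c\phi,\qquad \theta=\frac{\theta_++\theta_-}2,\qquad \eta=\frac{\theta_+-\theta_-}2 .
$$
The numbers $e^{-it}\zeta_+$ and $e^{-it}\zeta_-$ are complex conjugates, so their sum is real. By (6) and (7), this says
$$
z\sinh\theta\cosh\eta\,\cos t=\cos\phi\,\cos\tfrac{\psi_+-\psi_-}2\,\sin t .
$$
Adding the two formulas for $\sin\psi_\pm$ in (7) gives
$$
z\cosh\theta\cosh\eta=\sin\phi\,\cos\tfrac{\psi_+-\psi_-}2>0 .
$$
Dividing, we obtain $\sinh\theta\,\sin\phi\cos t=\cosh\theta\,\cos\phi\sin t$. Equivalently,
$$
e^{2\theta}\sin(\phi-t)=\sin(\phi+t).
$$
Since $0<t<\phi<\pi$, this forces $\phi+t<\pi$. So $\phi$ lies in the domain of $\rho$ and $G$. Using $e^{2\theta_0}=(1+c)/(1-c)$, we conclude that
$$
\theta_0-\theta=\rho(\phi).
$$

*Step 3: a differential inequality.* Write $\rho=\rho(\phi)$, $C=\cosh^2\rho$ and $Z=\sinh^2\eta$. Then $\cosh(\theta_\pm-\theta_0)=\cosh(\rho\mp\eta)$, and $\cosh(\rho-\eta)\cosh(\rho+\eta)=C+Z$. By (8),
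$$
\begin{aligned}
(q\dot\phi)^2&\le\frac14\left|\frac{e^{it}}{\cosh(\rho-\eta)}+\frac{e^{-it}}{\cosh(\rho+\eta)}\right|^2\\
&=\frac{C(1+Z)\cos^2t+(C-1)Z\sin^2t}{(C+Z)^2}\\
&=\frac{G(\phi)^2C^2+CZ-Z\sin^2t}{C^2+2CZ+Z^2}.
\end{aligned}
$$
Comparing numerator and denominator term by term gives
$$
q\dot\phi\le\max\{G(\phi),1/\sqrt2\},\qquad\text{with strict inequality if }\eta\ne0.\tag{9}
$$

*Step 4: geodesic arcs.* Apply the above to a geodesic arc of length $\ell_*$. Here $\zeta=\cos u$, so $\psi_+=\psi_-=\phi$, $\eta=0$ and $\omega=1$. Equation (8) becomes $q\dot\phi=G(\phi)$. At $u=\ell_*/2$, equation (6) is solved by $\psi_*$, by the definition of $\ell_*$. Therefore
$$
\frac{\ell_*}2=\int_0^{\psi_*}\frac{q\,dx}{G(x)}<\frac{q\psi_*}\alpha .\tag{10}
$$
This shows that $\beta>0$.

*Step 5: integration.* Return to the general arc, and define
$$
H(y)=\int_0^y\frac{q\,dx}{\max\{G(x),\alpha\}} .
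$$
The function $H$ is convex, and strictly convex on $[0,\psi_*]$. We have $H(\psi_*)=\ell_*/2$ by (10), and $H'(\psi_*)=q/\alpha$. Since $\alpha>1/\sqrt2$, inequality (9) gives $\frac d{du}H(\phi(u))\le1$. Hence
$$
\frac\ell2\ \ge\ H(\phi(h))\ \ge\ \frac{\ell_*}2+\frac q\alpha\bigl(\phi(h)-\psi_*\bigr).\tag{11}
$$
As $E(\gamma)+E(\bar\gamma)=4q\phi(h)$, this is (5).

*Step 6: equality.* Suppose both inequalities in (11) are equalities. The first gives $q\dot\phi=\max\{G(\phi),\alpha\}$ on $(0,h]$. By (9), we then have $\eta=0$ and $\phi\le\psi_*$ throughout. The second gives $\phi(h)\ge\psi_*$. So $\phi(h)=\psi_*$ and $\ell=\ell_*$.

For small $u$, equation (7) and $\eta=0$ give $\psi_+=\psi_-$. Then (8) gives $q\dot\phi=G(\phi)\operatorname{Re}\omega$, so $\omega=1$. Thus $\zeta$ is real and $\dot\zeta=-\sqrt{1-\zeta^2}<0$, which yields $\zeta=\cos u$. An initial piece of $\gamma$ therefore has length equal to the distance between its endpoints. So the circle containing $\gamma$ is a great circle. ∎

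## 4. Proof of Theorem A

It suffices to consider a minimizer. In each region $R_i$ choose one face $M_i$ of largest area. Call these $n$ faces *main* and all other faces *minor*. Let

- $a$ be the total area of the minor faces,
- $s$ be the sum of the perimeters of the minor faces,
- $N$ be the number of edges that separate two main faces.

By Lemma 1(b), the main faces span a simple planar subgraph of the dual graph. Hence $N\le3n-6$.

**Proposition 5.** *Every minimizer with $n\ge3$ satisfies*
$$
2\alpha(L-\Lambda_n)\ \ge\ (2\alpha-1)s-\sqrt{n-1}\;a+2\beta(3n-6-N).\tag{12}
$$

*Proof.* Let $b$, $\sigma$ and $\tau$ be the total lengths of the main–main, main–minor and minor–minor edges. Then $L=b+\sigma+\tau$ and $s=\sigma+2\tau$.

Sum Lemma 2 over the main faces. Each main–main edge occurs once in each direction, and we apply (5) to it. Each main–minor edge occurs once, and we apply (4). Since $\alpha<1$, we get
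$$
\sqrt{n-1}\,(4\pi-a)\ \le\ 2\alpha b+2\beta N+\sigma\ \le\ 2\alpha L-(2\alpha-1)s+2\beta N .
$$
On the other hand, the definitions of the constants give
$$
4\pi\sqrt{n-1}=(3n-6)\cdot4q\psi_*=2\alpha\Lambda_n+2\beta(3n-6).
$$
Combining the two displays gives (12). ∎

A minor face has area $x\le A/2$, so its perimeter is at least $B(x)\ge\sqrt{2n-1}\;x$. Thus $s\ge\sqrt{2n-1}\;a$. By (3) and $\beta>0$, the right side of (12) is nonnegative, and it is positive if there is a minor face. This proves (1).

Suppose a partition has $L=\Lambda_n$. Then it is a minimizer, it has no minor faces, and equality holds in (5) for every edge. So every edge is a geodesic arc of length $\ell_*$. By (2), every face has $m=6-12/n$ sides, so $n\in\{3,4,6,12\}$.

The faces are congruent regular $m$-gons with angles $120^\circ$, and adjacent faces are mirror images in their common edge. One face therefore determines the partition, and it is the regular one.

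Conversely, a regular $m$-gon with angles $120^\circ$ has side $\ell$ given by $\cos(\ell/2)=\cos(\pi/m)/\sin(\pi/3)$. Since $\pi/m=\psi_*$, each of the four regular partitions has $3n-6$ edges of length $\ell_*$. This proves Theorem A and Corollary B. ∎

## 5. Five regions: connectedness

From now on $n=5$, so $A=4\pi/5$. The constants are
$$
\alpha=0.85445\ldots,\qquad \beta=0.1412\ldots,\qquad \Lambda_5=13.2193\ldots
$$

**Proposition 6.** *A minimizer for $n=5$ has no minor faces.*

*Proof.*

*Step 1: a competitor.* Take two equilateral geodesic triangles with angles $108^\circ$, centered at the poles and symmetric in the equator. Each has area $4\pi/5$. Joining corresponding vertices by meridians gives a partition into five equal areas. Its length is
$$
12\arccos\frac1{2\sin54^\circ}+6\arcsin(\cot60^\circ\cot54^\circ)=13.4518\ldots
$$
So a minimizer has $L<13.452$, and (12) gives
$$
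0.708\,s-2a+0.28\,(9-N)<0.4 .\tag{13}
$$

*Step 2: the minor faces are small.* Suppose a minor face has area $x\le A/2$. Apply the isoperimetric inequality to this face, to the rest of its region, and to the four other regions. This gives
$$
B(x)+B(A-x)\le2L-4B(A)<6.8 .
$$
The left side increases on $[0,A/2]$ and exceeds $6.9$ at $x=0.4$. So $x<0.4$.

The perimeter $y$ of this face therefore satisfies $y^2\ge x(4\pi-x)\ge12x$, and hence also $y\ge5x$. Summing over the minor faces gives $a\le s/5$ and $a\le s^2/12$.

The bound $a\le s/5$ and (13) give $s<1.3$. The bound $a\le s^2/12$ and (13) give $0.708s-s^2/6<0.4$. The left side of this last inequality increases on $[0,1.3]$ and exceeds $0.41$ at $s=0.7$. So $s<0.7$. Also $0.708s-2a\ge0$, so (13) gives $9-N\le1$. In summary,
$$
s<0.7,\qquad a<0.05,\qquad N\ge8 .\tag{14}
$$

*Step 3: a pressure bound.* Order the regions so that $p_1\ge\dots\ge p_5$, and put $K=p_1-p_5$. Every edge has $|\kappa|\le K$.

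For $1\le k\le4$, let $b_k$ be the total length of the edges between $M_i$ and $M_j$ with $i\le k<j$. The set $M_1\cup\dots\cup M_k$ has area between $kA-0.05$ and $kA$, and its perimeter is at most $b_k+s$. By the isoperimetric inequality, this perimeter exceeds $4.9$ for $k=1,4$ and exceeds $6.1$ for $k=2,3$. Hence
$$
b_1,b_4>4.2,\qquad b_2,b_3>5.4 .
$$

Sum (2) over $M_1,\dots,M_k$. Each face has at least three sides, so the right side is at most $k\pi/5+a$. On the left side:

- edges between two of these faces cancel;
- the edges counted in $b_k$ contribute at least $b_k(p_k-p_{k+1})$;
- edges adjacent to minor faces contribute at least $-Ks$, and at least $0$ when $k=1$.

It follows that
$$
p_1-p_2\le\frac{0.68}{b_1},\qquad p_k-p_{k+1}\le\frac{0.63k+0.05+0.7K}{b_k}\quad(k=2,3,4).
$$
Adding these four inequalities gives
$$
K\le3.25\left(\frac1{4.2}+\frac1{5.4}\right)+0.7K\left(\frac1{4.2}+\frac2{5.4}\right)\le1.376+0.426K .
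$$
Thus $K<2.4$.

*Step 4: the contradiction.* Let $\mathcal G$ be the subgraph of the dual triangulation induced by the main faces. It is a simple plane graph with five vertices and $N\ge8$ edges. A simple graph on five vertices that is not 2-connected has at most seven edges, so $\mathcal G$ is 2-connected.

Its complement therefore consists of $N-3$ discs, bounded by cycles whose lengths are at least $3$ and sum to $2N$. Since $2N-3(N-3)\le1$, each of these cycles has length at most $4$.

Suppose there is a minor face. Then one of the discs, $D$, contains $V\ge1$ vertices of the triangulation in its interior, and all of them are minor faces. Let $k\le4$ be the length of its boundary cycle. Let $j$ be the number of edges joining an interior vertex of $D$ to a boundary vertex.

Since $\mathcal G$ is induced, no edge inside $D$ joins two boundary vertices. Every boundary vertex is joined to an interior vertex: otherwise the triangle at that corner would have all three sides in $\mathcal G$, and would be all of $D$. So $j\ge k$.

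By Euler's formula there are $3V+k-3$ edges inside $D$. The degrees of the interior vertices thus sum to $2(3V+k-3)-j$. So the corresponding minor faces satisfy
$$
\sum\bigl(6-m(F)\bigr)=6-2k+j\ge6-k\ge2 .
$$
Summing (2) over these faces and using (14), we obtain
$$
\frac{2\pi}3\le a+Ks<0.05+2.4\cdot0.7=1.73 ,
$$
which is false. ∎

## 6. Five regions: proof of Theorem C

By Proposition 6 and Lemma 1(b), the dual graph of a minimizer is a simple triangulation with five vertices. It has nine edges, so it is the complete graph on five vertices with one edge removed.

The partition is therefore combinatorially a triangular prism. It has three mutually adjacent quadrilaterals $Q_1,Q_2,Q_3$ and two triangles $T,T'$, each adjacent to every $Q_i$.

*Step 1: a Möbius symmetry.* Take the vectors $w_F$ of Lemma 1(a), translated so that $w_{Q_1}+w_{Q_2}=0$. Put $w=w_{Q_1}-w_{Q_2}=(v,\kappa)$, and let $S$ be the circle containing the edge between $Q_1$ and $Q_2$. The Lorentz reflection $J(y)=y-2\langle y,w\rangle w$ acts on the null rays $\mathbb R_+(x,1)$, $x\in S^2$, as the inversion $\iota$ in $S$.

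Let $F\mapsto F^*$ exchange $Q_1$ and $Q_2$ and fix the other three faces. This is an orientation-reversing automorphism of the combinatorial prism.

For $F\in\{Q_3,T,T'\}$, both $w_F-w/2$ and $w_F+w/2$ are unit vectors, so $\langle w_F,w\rangle=0$. Hence $Jw_F=w_{F^*}$ for all five faces. Consequently
$$
f_{F^*}(\iota x)=\mu(x)f_F(x),\qquad\text{where}\quad\mu(x)=\frac1{1-2\kappa(v\cdot x-\kappa)}>0 .\tag{15}
$$
Here $1/\mu(x)$ is the last coordinate of $J(x,1)$, and $\mu$ is the conformal factor of $\iota$.

We claim that $\iota$ maps each face $F$ onto $F^*$. Suppose $F_1,F_2,F_3$ meet at a vertex. The equations $f_{F_1}=f_{F_2}=f_{F_3}$ describe the intersection of two transversal circles, so they have exactly two solutions on $S^2$. Around each solution there are three sectors, according to which of the three functions is largest. The cyclic orders of the sectors at the two solutions are opposite, because two oriented circles cross with opposite signs at their two intersection points. Near the actual vertex, the sectors are the three faces.

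A vertex is thus determined by its three vectors and the cyclic order of its faces. Both $\iota$ and $*$ reverse orientation. So by (15), $\iota$ maps the vertex of $F_1,F_2,F_3$ to the vertex of $F_1^*,F_2^*,F_3^*$.

An oriented edge is determined by its oriented circle and its initial and final vertices. It follows in the same way that $\iota$ maps the edge between $F_1$ and $F_2$ to the edge between $F_1^*$ and $F_2^*$. This proves the claim.

*Step 2: the symmetry is an isometry.* The inversion $\iota$ fixes $S$ pointwise and maps $Q_1$ onto the disjoint face $Q_2$. So $Q_1$ does not meet $S$, and $v\cdot x-\kappa$ has constant sign on $Q_1$.

If $\kappa\ne0$, then either $\mu>1$ throughout $Q_1$ or $\mu<1$ throughout $Q_1$. This contradicts
$$|Q_1|=|Q_2|=\int_{Q_1}\mu^2 .$$
Hence $\kappa=0$, the circle $S$ is a great circle, and $\iota$ is an ordinary reflection.

The same holds for each pair $Q_i,Q_j$. The unit normals of the three mirror planes are the spatial parts of $w_{Q_1}-w_{Q_2}$, $w_{Q_2}-w_{Q_3}$ and $w_{Q_3}-w_{Q_1}$, and they sum to zero. So the planes share an axis. The products of two different reflections are the rotations by $\pm120^\circ$ about this axis. These rotations permute the $Q_i$ cyclically and preserve $T$ and $T'$.

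*Step 3: identification.* The three closed edges between quadrilaterals are disjoint and are permuted cyclically by the rotations. So they avoid the poles of the axis, and they are meridian arcs $120^\circ$ apart. By symmetry, the vertices of $T$ are the ends of these arcs nearer one pole, which we call the north pole. The vertices of $T'$ are the other ends.

Project stereographically from the south pole. The vertices of $T$ form an equilateral triangle centered at the origin, and the meridian edges leave them radially outward.

The edge between $T$ and $Q_1$ is a circular arc joining two of these vertices. It lies on the same side of the mirror $S$ as $Q_1$, and it leaves the vertex on $S$ at $120^\circ$ to the outward radial direction. Its endpoints and initial direction determine it: it is the $60^\circ$ arc centered at the third vertex.

So the image of $T$ is a Reuleaux triangle centered at the origin. The spherical area of such a triangle increases strictly under dilation, so $|T|=4\pi/5$ determines its size. The same argument applies to $T'$ from the opposite pole. Its vertices lie on the same three meridians, so $T'$ is the mirror image of $T$ in the equator.

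Every minimizer is therefore the Reuleaux prism. Since a minimizer exists, Theorem C follows. ∎
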